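\documentclass{amsart}
\usepackage{amsmath,amssymb}

\title{The definable pigeonhole principle in fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\irr}{irr}

\begin{document}

\begin{abstract}
We determine the fields in which every definable injection of a definable
set into itself is surjective. They are the finite fields and the perfect
pseudo algebraically closed fields with procyclic absolute Galois group. In
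every other field, some nonempty definable set is in definable bijection
with two disjoint copies of itself. This gives a converse to the theorem of
Ax on injective maps, and classifies the fields whose partially ordered
Grothendieck ring is non-trivial.
\end{abstract}

\maketitle

In 1968, Ax \cite[\S14]{Ax} deduced from the pigeonhole principle for
finite sets that an injective endomorphism of a complex algebraic variety
is surjective. His argument works for all definable maps, and over every
field which satisfies the sentences true in all algebraic extensions of
finite fields. Kraj\'{\i}\v{c}ek and Scanlon \cite{KS} asked how much of
finite combinatorics remains true for the definable sets of a given
structure, and studied this by means of the Grothendieck ring and a
partially ordered version of it. Answering questions of B\'elair, Denef and
Kraj\'{\i}\v{c}ek, Cluckers and Haskell \cite{CH} showed that very little
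remains true in $\Q_p$ and in many other $\Z$-valued fields; see also
\cite{C}. A key step of their proof is a definable bijection between a
nonempty set and two disjoint copies of it. One would like to know which
fields behave like those of Ax, which behave like those of Cluckers and
Haskell, and whether there is anything in between. The relevant notions are
the following ones, from \cite{KS} and \cite{K}.

\begin{definition}
Let $\M$ be a structure with at least two elements. Definable will always
mean definable with parameters. For definable sets $X$ and $Y$, write
$X\cong Y$ if there is a definable bijection $X\to Y$, and $X\leq Y$ if
there is a definable injection $X\to Y$. Write $X\sqcup Y$ for the disjoint
union, and $kX$ for the disjoint union of $k$ copies of $X$. We say that
$\M$ satisfies the \emph{pigeonhole principle} if every definable injection
of a definable set into itself is surjective. It satisfies the \emph{weak
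pigeonhole principle} if there is no nonempty definable $X$ with $2X\leq X$.
\end{definition}

\noindent The first principle implies the second. By \cite{KS}, the first
holds if and only if the partially ordered Grothendieck ring of $\M$ is
non-trivial. As for the second, suppose that $(k+1)X\leq kX$ for some $k$
and some nonempty $X$. By iteration, $Z=kX$ satisfies $2Z\leq Z$, say
$Z\cong 2Z\sqcup Z'$, and then $Y=Z\sqcup Z'$ satisfies $2Y\cong Y$. So the
weak principle excludes all inequalities $(k+1)X\leq kX$ with $X$ nonempty,
and it fails exactly when $Y\sqcup Y\cong Y$ for some nonempty definable
$Y$.

We settle the question for all fields. Recall that a field $K$ is
\emph{pseudo algebraically closed} (PAC) if every geometrically integral
variety over $K$ has a $K$-point. We prove in Theorem~\ref{main} that
\emph{for fields the two principles are equivalent, and they hold exactly
in the finite fields and in the perfect PAC fields with procyclic absolute
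Galois group}. These are precisely the fields to which the argument of Ax
applies. Thus the pigeonhole principle, together with the field axioms,
axiomatizes the theory of the algebraic extensions of finite fields, and
every field which is not a model of this theory has a definable paradox of
the Banach--Tarski kind. In Theorem~\ref{affine} we show that the paradox
can be found in copies of an affine space if the field is bounded, but not
in general.

The closest earlier results are due to Halupczok and to Scanlon. Answering
a question of Hrushovski, Halupczok \cite{H} proved that a bounded perfect
PAC field carries a suitable measure on its definable sets if and only if
its absolute Galois group is procyclic. There the PAC property is a
hypothesis, while for us it is the main conclusion. Scanlon \cite{S} (see
\cite[\S6.3]{AMSW}) proved that a field with a non-trivial \emph{strong}
ordered Euler characteristic is perfect and has absolute Galois group
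$\widehat\Z$. The word strong refers to a Fubini axiom, by which a
$k$-to-one map divides sizes by $k$. Nothing of this kind follows from the
pigeonhole principle, as squaring on $\mathbb{C}^\times$ shows, and we have
no description of the definable sets to start from.

The first half of our proof (Propositions \ref{index}--\ref{weight})
finds a substitute for the Fubini axiom. We take an invariant measure from
a theorem of Tarski, and use random polynomials and power residues to tell
apart the points of a finite fibre. Power residues were used to break
symmetries of finite sets by Beyarslan and Hrushovski \cite{BH}. The second
half (Propositions \ref{zeta}--\ref{curves}) produces rational points. It
uses a relative form of Scanlon's count of irreducible polynomials, and the
classical proof that the zeta function of a curve is rational, in the
geometric form of Kapranov \cite{Ka} and Litt \cite{L}. It ends with a
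positivity argument in the spirit of Rankin's method, as used in \cite{De}.

\medskip

Fix an infinite field $K$, in the language of rings. We write $\Gal(F)$ for
the absolute Galois group of a field $F$. A finite extension of $K$ is
regarded as a definable set by the choice of a basis. We will apply
Tarski's theorem \cite[Theorem 9.1]{W} twice. It reads as follows.
\emph{Let $S$ be a commutative monoid, and write $a\leq b$ if $a+c=b$ for
some $c\in S$. If $\varepsilon\in S$ and
$(k+1)\varepsilon\not\leq k\varepsilon$ for all $k\geq 0$, then there is an
additive map $S\to[0,\infty]$ which sends $\varepsilon$ to $1$.} Let $S(K)$
be the monoid of definable sets modulo $\cong$, under disjoint union.

By a \emph{Kummer pair} we mean a group $A$ with an endomorphism $\varphi$,
obtained from a finite extension $L$ of $K$ and a prime $l$ in one of two
ways:
\begin{itemize}
\item $l\neq\operatorname{char}K$, the field $L$ contains the $l$-th roots
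of unity, $A=L^\times$ and $\varphi(x)=x^l$;
\item $l=\operatorname{char}K$, $A=(L,+)$ and $\varphi(x)=x^l-x$.
\end{itemize}
In both cases the kernel of $\varphi$ has order $l$. We write $*$ for the
group law and put $N=\varphi(A)$. The \emph{index} of the pair is $[A:N]$.
If $K$ is perfect and not algebraically closed, then some Kummer pair has
index greater than $1$. Indeed, some finite extension of $K$ has a cyclic
extension of prime degree $l$. This is still so after adjoining the $l$-th
roots of unity, and Kummer theory or Artin--Schreier theory applies.

\begin{proposition}\label{index}
\textup{(i)} If $K$ is not perfect, then $2K\leq K$.

\textup{(ii)} If $K$ satisfies the weak pigeonhole principle, then every
Kummer pair has finite index.
\end{proposition}

\begin{proof}
(i) Let $p$ be the characteristic, and let $t\in K$ not be a $p$-th power.
As in \cite{CH}, the map $(x,y)\mapsto x^p+ty^p$ is injective, so
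$2K\leq K\times K\leq K$.

(ii) Suppose that $[A:N]$ is infinite. By Tarski's theorem there is an
additive map $\nu:S(K)\to[0,\infty]$ with $\nu(N\times L^l)=1$. If $B$ is a
coset of $N$ or a point, then $L$ contains infinitely many disjoint
definable copies of $B$, so $\nu(N\times B\times L^{l-1})=0$. Choose
distinct cosets $N_1,N_2$ of $N$ and put $D=L\setminus(N_1\cup N_2)$. It
follows that
\[
 \nu(N\times A\times D^{l-1})=1.
\]
Let $H\cong L^l$ be the set of polynomials in one variable over $L$ of
degree less than $l$. Let $Z$ be the set of all $(x,h)\in A\times H$ such
that $h(x)\notin D$, and $h(\zeta*x)\in D$ for the $l-1$ non-trivial
elements $\zeta$ of $\ker\varphi$. By Lagrange interpolation,
\[
 Z\cong A\times(N_1\cup N_2)\times D^{l-1},
\]
so $\nu(Z)=2$. On the other hand, if $(x,h)\in Z$, then $x$ is the only
point of its $\varphi$-fibre at which $h$ takes a value outside $D$. Hence
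$(x,h)\mapsto(\varphi(x),h)$ is an injection $Z\to N\times H$, and
$\nu(Z)\leq1$. This is a contradiction.
\end{proof}

\begin{definition}
The infinite field $K$ satisfies \emph{condition $(*)$} if it is perfect,
it has a Kummer pair with $1<[A:N]<\infty$, and $(k+1)K^n\not\leq kK^n$ for
all $k$ and $n$.
\end{definition}

Suppose that $(*)$ holds. We claim that there are additive maps
$\mu_n:S(K)\to[0,\infty]$, for $n\geq0$, such that
\begin{gather}
 \mu_n(K^n)=1,\qquad \mu_{n+1}(X\times K)=\mu_n(X),\label{stable}\\
 \mu_n(X)=\sup\{\mu_{n+r}(B)\mid r\geq0,\ B\subset X\times K^r
 \text{ definable},\ \mu_{n+r}(B)<\infty\}.\label{inner}
\end{gather}
To see this, form the direct limit of $S(K)\to S(K)\to\cdots$, where each
arrow is $X\mapsto X\times K$, and let $\varepsilon$ be the class of a point
in the first term. An inequality $(k+1)\varepsilon\leq k\varepsilon$ would
give $(k+1)K^n\leq kK^n$ for some $n$. So Tarski's theorem yields additive
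maps $\mu'_n$ which satisfy \eqref{stable}. Define $\mu_n(X)$ by the right
hand side of \eqref{inner}, with $\mu'$ in place of $\mu$. Since we can
increase $r$ by replacing $B$ with $B\times K$, the maps $\mu_n$ are
additive and satisfy \eqref{stable}. They agree with the $\mu'_n$ wherever
the latter are finite, and \eqref{inner} follows.

The next proposition says that, after adding parameters, almost every point
of a finite fibre can be singled out definably.

\begin{proposition}\label{choice}
Suppose that $(*)$ holds. Let $f:X\to Y$ be a definable map whose fibres
have at most $d$ elements, and let $c<\mu_n(X)$ be a real number. Then there
are $r\geq0$ and a definable set $B\subset X\times K^r$ with
$\mu_{n+r}(B)>c$, such that $B$ is a finite union of definable sets on each
of which $f\times\mathrm{id}$ is injective.
\end{proposition}

\begin{proof}
By \eqref{inner} we may suppose that $\mu_n(X)$ is finite. Say
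$X\subset K^a$. Fix a Kummer pair as in $(*)$, and let $H\cong K^b$ be the
set of polynomials over $L$ in $a$ variables of total degree less than $d$.
For $x\in X$, let $S_x$ be the set of points $x'\neq x$ with $f(x')=f(x)$.

Consider the linear forms $\lambda(z)=\sum_i t^{i-1}z_i$ for a fixed list
of $(a-1)(d-1)+1$ distinct values $t\in K$. For each $x$, one of them
satisfies $\lambda(x)\neq\lambda(x')$ for all $x'\in S_x$. Take the first
such $\lambda$ and put
\[
 e_x(z)=\prod_{x'\in S_x}
 \frac{\lambda(z)-\lambda(x')}{\lambda(x)-\lambda(x')}.
\]
Then $x\mapsto e_x$ is a definable map $X\to H$, we have $e_x(x)=1$, and
$e_x$ vanishes on $S_x$.

Let $s\geq1$ and write $\mu=\mu_{n+bs}$. Let $T$ be the set of all
$(x,h)\in X\times H^s$ such that $h_j(x)\in A$ for $j=1,\dots,s$. The subset
of $X\times H^s$ given by $h_j(x)=0$ has infinitely many disjoint copies in
$X\times H^s$, obtained by adding constants to $h_j$, so it has measure
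zero. Hence $\mu(T)=\mu_n(X)$. The group $A^s$ acts on $T$ by definable
bijections: an element $\gamma$ fixes $x$ and replaces each $h_j$ by
\[
 h_j+\bigl((\gamma_j*h_j(x))-h_j(x)\bigr)e_x .
\]
This changes the value of $h_j$ at $x$ into $\gamma_j*h_j(x)$, and does not
change its values on $S_x$.

Partition $L$ into the cosets of $N$, together with $\{0\}$ if
$A=L^\times$. The \emph{$h$-pattern} of a point $z\in K^a$ is the list of
the parts which contain $h_1(z),\dots,h_s(z)$. There are finitely many
possible patterns. Let $T'$ be the set of $(x,h)\in T$ such that $x$ has the
same $h$-pattern as some point of $S_x$. Let $\gamma$ run through a set of
representatives for $A^s/N^s$. For a given $(x,h)\in T$, the points
$\gamma(x,h)$ give pairwise distinct patterns to $x$, and they all give the
same patterns to the points of $S_x$. So at most $d-1$ of them lie in $T'$.
In other words, the sets $\gamma^{-1}T'$ cover each point of $T$ at most
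$d-1$ times. Therefore
\[
 [A:N]^s\,\mu(T')\leq(d-1)\mu_n(X).
\]
For large $s$, the set $B=T\setminus T'$ has $\mu(B)>c$. Partition $B$
according to the $h$-pattern of $x$. Then $f\times\mathrm{id}$ is injective
on each part.
\end{proof}

We now pass from definable sets to varieties. From here until
Corollary~\ref{star}, $K$ is perfect, and a \emph{variety} is a smooth
quasi-projective $K$-scheme of pure dimension, not necessarily connected.
The set $V(K)$ is definable, and morphisms induce definable maps. By a
\emph{point} of $V$ we mean a field $F\supset K$ together with an element
$v\in V(F)$. For an \'etale morphism of varieties $W\to V$, let $n_W(v)$ be
the number of elements of $W(F)$ above $v$. A \emph{counting function} on
$V$ is a $\Q$-linear combination of such functions $n_W$. Equalities and
inequalities between counting functions are meant to hold at all points,
over all fields $F\supset K$.

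Counting functions are bounded and include the rational constants. By taking
fibre products, we see that they are closed under multiplication and under
pullback along morphisms. If $\pi:W\to V$ is \'etale and $f$ is a counting
function on $W$, then
\[
 (\pi_!f)(v)=\sum_{w\in W(F),\ \pi(w)=v}f(w)
\]
is a counting function on $V$. Let $G$ be a finite group and $X\to V$ a
$G$-torsor, with $G$ acting on the right. For a point $v\in V(F)$, a
geometric point $x$ above $v$ gives a homomorphism $\rho:\Gal(F)\to G$ by
$\sigma x=x\rho(\sigma)$. Its image $D_v$, which is well defined up to
conjugacy, is the \emph{decomposition group} of $v$. For a subgroup $H$ of
$G$, the number $n_{X/H}(v)$ is the number of fixed points of $D_v$ on
$G/H$. The matrix of these numbers, indexed by conjugacy classes of
subgroups, is triangular with nonzero diagonal; it is Burnside's table of
marks. Hence \emph{every $\Q$-valued function of the conjugacy class of
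$D_v$ is a counting function}.

\begin{definition}
A \emph{weight} is a real-valued function $m$ on the isomorphism classes of
varieties such that
\begin{itemize}
\item[(a)] $\sum_i c_i\,m(W_i)\geq0$ whenever the $W_i$ are \'etale over a
variety $V$, the $c_i$ are rational, and $\sum_i c_i\,n_{W_i}\geq0$;
\item[(b)] $m(V\times\A^1)=m(V)$, and $m(U)=m(V)$ for $U$ dense and open in
$V$;
\item[(c)] $m(V)=0$ if $V(K)$ is empty.
\end{itemize}
It is \emph{multiplicative} if $m(\Spec K)=1$ and $m(V\times W)=m(V)m(W)$
for all $V,W$.
\end{definition}

\begin{proposition}\label{weight}
If $(*)$ holds, then there is a multiplicative weight.
\end{proposition}

\begin{proof}
We first show that $m(V)=\mu_{\dim V}(V(K))$ is a weight. Let $W$ and $W'$
be \'etale over a variety $V$ of dimension $n$. We claim that
\begin{equation}\label{monotone}
 n_W\leq n_{W'}\quad\text{implies}\quad m(W)\leq m(W').
\end{equation}
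Let $c<m(W)$, and let $B\subset W(K)\times K^r$ be given by
Proposition~\ref{choice} for the map $W(K)\to V(K)$. Take an elementary
extension $K'$ of $K$ and a pair $(v,t)\in V(K')\times K'^r$. Let $F$ be the
definable closure in $K'$ of $K$, $v$ and $t$. It is a field, and
$v\in V(F)$. Since the projection of $B$ to $V(K)\times K^r$ is piecewise
injective, every $(w,t)\in B(K')$ above $(v,t)$ has $w\in W(F)$. By the
hypothesis, applied over $F$, there are at least as many elements of $W'(F)$
above $v$ as there are such $w$. So there is an injection of the fibre of
$B(K')$ above $(v,t)$ into the fibre of $W'(K')$ above $v$ which is
definable over $K$, $v$ and $t$. By compactness, there is a finite list of
formulas over $K$ such that, for every $(v,t)$, one of them defines such an
injection with $(v,t)$ as parameters. Using the first one which does, we
obtain $B\leq W'(K)\times K^r$. Thus $c<m(W')$, which proves
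\eqref{monotone}.

If $V$ is \'etale over $\A^n$ with $n_V\leq d$, then $m(V)\leq d$ by
\eqref{monotone}. Every variety is covered by finitely many open sets of
this kind, so $m$ takes finite values. Now (a) follows from
\eqref{monotone} by clearing denominators and collecting the terms of each
sign into a disjoint union. If $Z$ is a variety of dimension $n'<n$, then
$Z(K)\times K^{n-n'}$ has finite $\mu_n$-measure and contains infinitely
many disjoint copies of $Z(K)$, so $\mu_n(Z(K))=0$. As $K$ is perfect, the
complement of a dense open subset of a variety is a finite union of
varieties of smaller dimension. Together with \eqref{stable}, this gives
(b). Condition (c) is clear, and $m(\Spec K)=1$.

To obtain multiplicativity we use a standard argument on extreme points. Let
$m$ now be any weight and let $V$ be a variety. After shrinking $V$, choose
an \'etale map $V\to\A^n$ and a positive integer $d$ with $n_V\leq d$. By
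(a) and (b),
\begin{equation}\label{bound}
 0\leq m(V)\leq d\cdot m(\Spec K).
\end{equation}
So the weights with $m(\Spec K)=1$ form a nonempty compact convex set for
pointwise convergence. By the Krein--Milman theorem we can take $m$ to be an
extreme point. The function $m_V(W)=m(V\times W)$ is a weight, and so is
$d\cdot m-m_V$. For the latter, (a) holds because the product of $d-n_V$
with a non-negative counting function on a variety $V'$ is a non-negative
counting function on $\A^n\times V'$. By \eqref{bound}, a weight which
vanishes at $\Spec K$ is zero. Since $d\cdot m=m_V+(d\cdot m-m_V)$ and $m$
is extreme, $m_V$ is therefore a scalar multiple of $m$. Evaluating at
$\Spec K$, we find that $m_V=m(V)\,m$.
\end{proof}

For the next three propositions, fix a multiplicative weight $m$. For a
counting function $f=\sum_i c_i\,n_{W_i}$ on $V$, put
\[
 \int_V f=\sum_i c_i\,m(W_i).
\]
By (a), this is well defined, linear and monotone in $f$. By (b), it depends
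only on the restriction of $f$ to a dense open subset. We have
$\int_V\pi_!f=\int_Wf$ for \'etale $\pi:W\to V$, and
$\int_{V\times V'}f(v)f'(v')=\int_Vf\cdot\int_{V'}f'$.

A \emph{curve} is a geometrically connected variety of dimension one. For a
curve $C$, let $C^{[k]}$ be the quotient by the symmetric group of the
variety of $k$-tuples of distinct points of $C$. Its points over $F$ are the
effective divisors of degree $k$ on $C_F$ which are \'etale over $F$. Let
$\irr_k$ take the value $1$ at the irreducible divisors and $0$ at the
others. This is a counting function, since it records whether the
decomposition group is transitive. Put $z_0(C)=1$ and, for $k\geq1$,
\[
 z_k(C)=m(C^{[k]}),\qquad w_k(C)=k\int_{C^{[k]}}\irr_k .
\]
These numbers depend only on the function field of $C$, and $w_1(C)=m(C)$.

\begin{proposition}\label{zeta}
Let $C$ be a curve.

\textup{(i)} We have the identity of formal power series
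\[
 \sum_{k\geq0}z_k(C)T^k=\exp\Bigl(\sum_{k\geq1}w_k(C)\frac{T^k}{k}\Bigr).
\]
In particular, $w_k(\A^1)=1$ for all $k$.

\textup{(ii)} Suppose that the smooth projective model of $C$ has genus at
most $g$ and carries an effective divisor of degree $e$ defined over $K$.
Then $z_{k+e}(C)=z_k(C)$ for all $k\geq2g$.
\end{proposition}

\begin{proof}
(i) For positive integers with $k_1+\dots+k_r=k$, the tuples of pairwise
disjoint divisors form a dense open subset of
$C^{[k_1]}\times\dots\times C^{[k_r]}$. Addition of divisors is an \'etale
map $\pi$ from this subset to $C^{[k]}$. A divisor with $r$ irreducible
components is an ordered sum of irreducible divisors in exactly $r!$ ways.
So on $C^{[k]}$ we have
\[
 1=\sum_{r\geq1}\frac1{r!}\sum_{k_1+\dots+k_r=k}
 \pi_!(\irr_{k_1}\cdots\irr_{k_r}).
\]
Integration gives the identity. Since $(\A^1)^{[k]}$ is the open subset of
$\A^k$ formed by the separable monic polynomials of degree $k$, we have
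$z_k(\A^1)=1$ for all $k$, and hence $w_k(\A^1)=1$.

(ii) We may suppose that $C$ is projective. Let $D_0$ be the given divisor,
and let $Z$ be the scheme of pairs $(D,D')\in\Sym^kC\times\Sym^{k+e}C$ such
that $D'$ is linearly equivalent to $D+D_0$. For any $D\in\Sym^kC$ and
$D'\in\Sym^{k+e}C$, the divisors $D+D_0$ and $D'-D_0$ have degree at least
$2g$. By the Riemann--Roch theorem and base change, the spaces
$H^0(C,\mathcal O(D+D_0))$ and $H^0(C,\mathcal O(D'-D_0))$ are the fibres of
vector bundles of positive rank on $\Sym^kC$ and on $\Sym^{k+e}C$. The
scheme $Z$ is the bundle of lines in each of them. Vector bundles are
locally trivial for the Zariski topology, so (b) gives
$z_k(C)=m(\Sym^kC)=m(Z)=m(\Sym^{k+e}C)=z_{k+e}(C)$.
\end{proof}

Decomposition groups turn out to be cyclic almost everywhere. Their
generators will take the place of Frobenius elements.

\begin{proposition}\label{cyclic}
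Let $X\to V$ be a torsor under a finite group $G$. Put $\kappa(v)=0$ if
$D_v$ is cyclic and $\kappa(v)=1$ otherwise. Then $\int_V\kappa=0$.
\end{proposition}

\begin{proof}
For a subgroup $H$, let $\iota_H$ be the indicator function of the points of
$X/H$ whose decomposition group in the torsor $X\to X/H$ is all of $H$. Let
$\pi_H:X/H\to V$ be the projection. Then
$\kappa\leq\sum_H(\pi_H)_!\iota_H$, where $H$ runs through the non-cyclic
subgroups. So it is enough to prove that $\int_V\iota=0$ when $G$ is not
cyclic and $\iota=\iota_G$.

A finite group with at most one subgroup of each order is cyclic. So for
some $k$, the number $s$ of subgroups of index $k$ in $G$ is at least $2$.
For such a subgroup $H$, let $E_H$ be the vector bundle of rank $k$ on $V$
whose fibre at $v\in V(F)$ is the \'etale $F$-algebra $R_{H,v}$ of functions
on $\pi_H^{-1}(v)$. Let $E_H^\circ$ be the dense open subset of elements with
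separable characteristic polynomial. The characteristic polynomial defines a
morphism
\[
 E_H^\circ\to V\times(\A^1)^{[k]}.
\]
It is \'etale, since after base change to $X$ it is the map which forgets
the order of $k$ distinct points. The number $n_{E_H^\circ}(v,P)$ is the
number of $F$-isomorphisms $F[T]/(P)\to R_{H,v}$.

If $\iota(v)=1$, then the fibre of $X$ at $v$ is the spectrum of a Galois
extension $F_v$ of $F$ with group $G$, and the $R_{H,v}$ are its subfields
of degree $k$ over $F$. The sum of the $n_{E_H^\circ}(v,P)$ is then the
number of $F$-embeddings of $F[T]/(P)$ in $F_v$. This is zero if $P$ is
reducible, and at most $k$ otherwise. Hence, at all points,
\[
 \sum_{[G:H]=k}\iota(v)\,n_{E_H^\circ}(v,P)\leq k\,\iota(v)\irr_k(P).
\]
Each term on the left has integral $\int_{E_H^\circ}\iota=\int_V\iota$,
because $E_H$ is trivial over a dense open subset of $V$. The right hand
side has integral $w_k(\A^1)\int_V\iota=\int_V\iota$. So
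$s\int_V\iota\leq\int_V\iota$, and $\int_V\iota=0$.
\end{proof}

\begin{proposition}\label{curves}
Every curve $C$ has $m(C)=1$.
\end{proposition}

\begin{proof}
\textbf{Step 1: auxiliary curves.} Write $K(C)$ as a separable extension of
$K(t)$, of degree $d$. Let $M$ be its Galois closure and $K_1$ the algebraic
closure of $K$ in $M$. Put
\[
 G=\Gal(M/K(t)),\quad G_0=\Gal(M/K_1(t)),\quad H=\Gal(M/K(C)),\quad e=|G_0|.
\]
Since $C$ is geometrically connected, $G_0$ acts transitively on the set
$\Omega=G/H$, which has $d$ elements. As $K$ is infinite, we can choose $t$
so that $M$ is unramified above $\infty$. Let $\Delta\subset\A^1$ be the
branch locus, $U=\A^1\setminus\Delta$, and $X\to U$ the $G$-torsor with
function field $M$. We may replace $C$ by $X/H$.

Choose $a_1,a_2,\ldots\in K$ such that the sets $\Delta+a_i$ are pairwise
disjoint. Let $X_i\to U+a_i$ be the translate of $X\to U$ by $a_i$, and put
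$C_i=X_i/H$, a curve isomorphic to $C$. Each $X_i$ has a $G$-equivariant map
to $\A^1_{K_1}$, on which $G$ acts through $G/G_0=\Gal(K_1/K)$. For
$i\neq j$, put
\[
 Y_{ij}=\bigl(X_i\times_{\A^1_{K_1}}X_j\bigr)/G,
\]
where $G$ acts diagonally. This is a finite \'etale cover of degree $e$ of
$(U+a_i)\cap(U+a_j)$, and $Y_{ij}$ is isomorphic to $Y_{ji}$.

Fix an embedding of $K_1$ in an algebraic closure $\bar K$ of $K$. Over
$\bar K$, the variety $Y_{ij}$ becomes the quotient by $G_0$ of the fibre
product of the connected covers $X_i\otimes_{K_1}\bar K$ and
$X_j\otimes_{K_1}\bar K$. The function fields of these two covers are Galois
over $\bar K(t)$ and have disjoint branch loci in the projective line. Their
intersection is everywhere unramified, and so equals $\bar K(t)$. Hence they
are linearly disjoint, and $Y_{ij}$ is a curve. By Castelnuovo's inequality
\cite[Theorem 3.11.3]{St}, their compositum has genus at most
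$g=2eg_M+(e-1)^2$, where $g_M$ is the genus of $M$. The same bound then
holds for $Y_{ij}$. The fibre above $\infty$ is a divisor of degree $e$ on
the projective model of $Y_{ij}$. So Proposition~\ref{zeta}(ii) gives
\begin{equation}\label{period}
 z_{2g+e}(Y_{ij})=z_{2g}(Y_{ij})\qquad\text{for all }i\neq j.
\end{equation}

\textbf{Step 2: an inequality at each point.} Let $I$ be a set of $n\geq2$
indices, and restrict all covers to $U'=\bigcap_{i\in I}(U+a_i)$. Let
$u\in U'(F)$ be a point such that $\Gal(F)$ acts through a cyclic group on
the disjoint union of the geometric fibres at $u$ of the $X_i$, $i\in I$. We
claim that
\begin{equation}\label{pointwise}
 \Bigl(\sum_{i\in I}\bigl(n_{C_i}(u)-1\bigr)\Bigr)^2\leq
 d\Bigl(ne+\sum_{i\neq j}\bigl(n_{Y_{ij}}(u)-1\bigr)\Bigr),
\end{equation}
where the last sum is over ordered pairs from $I$.

Let $\sigma\in\Gal(F)$ map to a generator of the cyclic group. Choose
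geometric points $x_i$ of $X_i$ above $u$ with a common image in
$\A^1_{K_1}$, and write $\sigma x_i=x_i\gamma_i$. The elements
$\gamma_i\in G$ lie in a single coset $Q$ of $G_0$. Let $\theta(\gamma)$ be
the number of fixed points of $\gamma$ on $\Omega$. Then
$n_{C_i}(u)=\theta(\gamma_i)$. Each geometric point of $Y_{ij}$ above $u$ is
represented by $(x_i,x_jh)$ for a unique $h\in G_0$, and $\sigma$ acts by
$h\mapsto\gamma_jh\gamma_i^{-1}$. Therefore
\[
 n_{Y_{ij}}(u)=\#\{h\in G_0\mid h\gamma_ih^{-1}=\gamma_j\}.
\]
For real functions on $Q$, put
$\langle\alpha,\beta\rangle=\frac1e\sum_{\gamma\in Q}\alpha(\gamma)\beta(\gamma)$.
Define
\[
 \alpha_i(\gamma)=\#\{h\in G_0\mid h\gamma_ih^{-1}=\gamma\}.
\]
Directly from the definitions we have, for $i\neq j$,
\[
 \langle\alpha_i,1\rangle=1,\quad
 \langle\alpha_i,\theta\rangle=n_{C_i}(u),\quad
 \langle\alpha_i,\alpha_j\rangle=n_{Y_{ij}}(u),\quad
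 \langle\alpha_i,\alpha_i\rangle\leq e.
\]
Since $G_0$ is transitive on $\Omega$, each element of $\Omega$ is fixed by
exactly $e/d$ elements of $Q$. So $\langle\theta,1\rangle=1$, and
$\langle\theta,\theta\rangle\leq d$ because $0\leq\theta\leq d$. Now
\eqref{pointwise} follows from the Cauchy--Schwarz inequality for $\theta$
and $\sum_i(\alpha_i-1)$.

\textbf{Step 3: integration.} Let $k\geq1$. For a counting function $f$ on
$U'^{[k]}$, put
\[
 \E_k(f)=k\int_{U'^{[k]}}\irr_k\cdot f .
\]
This functional is linear and monotone, and $\E_k(1)=1$ by
Proposition~\ref{zeta}(i). Since $\E_k((f-c)^2)\geq0$ for all $c\in\Q$, we
have $\E_k(f)^2\leq\E_k(f^2)$.

Let $W$ be one of the covers $C_i$ or $Y_{ij}$ of $U'$. Let $W^{(k)}$ be the
dense open subset of $W^{[k]}$ formed by the divisors whose $k$ geometric
points have distinct images in $U'$. It is finite \'etale over $U'^{[k]}$,
and such a divisor is irreducible exactly when its image is. Hence
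\[
 \E_k(n_{W^{(k)}})=w_k(W).
\]
An irreducible divisor $P\in U'^{[k]}(F)$ is the spectrum of a separable
extension $F'$ of $F$. It defines a point $u_P\in U'(F')$, and
$n_{W^{(k)}}(P)=n_W(u_P)$. In particular $0\leq w_k(Y_{ij})\leq e$.

The geometric points of the $X_i$, $i\in I$, which lie above the points of
$P$ form the fibre at $P$ of a finite \'etale cover of $U'^{[k]}$. Let
$\kappa$ be the function of Proposition~\ref{cyclic} for a Galois closure of
this cover, so that $\E_k(\kappa)=0$. If $P$ is irreducible and
$\kappa(P)=0$, then $\Gal(F)$ acts on this fibre through a cyclic group. The
same is true of its subgroup $\Gal(F')$, so \eqref{pointwise} holds at
$u_P$. As counting functions are bounded, \eqref{pointwise} holds at $u_P$
for every irreducible $P$ once we add a fixed multiple of $\kappa(P)$ to its
right hand side. Applying $\E_k$, we get
\[
 n^2\bigl(w_k(C)-1\bigr)^2\leq
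 d\Bigl(ne+\sum_{i\neq j}\bigl(w_k(Y_{ij})-1\bigr)\Bigr).
\]
With $\delta_k=(w_k(C)-1)^2/d$, this gives
\begin{equation}\label{average}
 \frac1{n(n-1)}\sum_{i\neq j}w_k(Y_{ij})\geq1+\delta_k-\frac e{n-1}.
\end{equation}

\textbf{Step 4: passage to a limit.} Let $s\geq1$. Colour each pair
$\{i,j\}$ by the integer parts of the numbers $s\,w_k(Y_{ij})$ for
$k=1,\dots,s$. There are finitely many colours, so by Ramsey's theorem there
is an infinite homogeneous set. Apply \eqref{average} to its finite subsets
$I$ and let $n$ tend to infinity. We find that any pair from the homogeneous
set gives a curve $Y_s=Y_{ij}$ with
\[
 w_k(Y_s)\geq1+\delta_k-1/s\qquad\text{for }k=1,\dots,s.
\]
Pass to a subsequence along which $w_k(Y_s)$ converges for every $k$, say to
$w_k\geq1+\delta_k$. By Proposition~\ref{zeta}(i), each $z_k(Y_s)$ converges
as well, say to $z_k$, and
\[
 (1-T)\sum_{k\geq0}z_kT^k=
 \exp\Bigl(\sum_{k\geq1}(w_k-1)\frac{T^k}k\Bigr).
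\]
All the numbers $w_k-1$ are non-negative, and $w_1-1\geq\delta_1$. Comparing
coefficients, we get $z_k-z_{k-1}\geq\delta_1^k/k!$ for all $k\geq1$. If
$\delta_1>0$, the sequence $(z_k)$ is strictly increasing. But
$z_{2g+e}=z_{2g}$ by \eqref{period}. So $\delta_1=0$, which means that
$m(C)=w_1(C)=1$.
\end{proof}

\begin{cor}\label{star}
If $(*)$ holds, then $K$ is PAC and $\Gal(K)$ is procyclic.
\end{cor}

\begin{proof}
Take a multiplicative weight, by Proposition~\ref{weight}. By
Proposition~\ref{curves} and (c), every curve has a $K$-point. This applies
to the smooth locus of any geometrically integral plane curve, so $K$ is PAC
by \cite[Theorem 11.2.3]{FJ}.

Let $L/K$ be a finite Galois extension with group $G$, and suppose that $G$
is not cyclic. For the torsor $\Spec L\to\Spec K$ we have
\[
 1\leq\kappa+\sum_{H\neq G}n_{\Spec L^H},
\]
since a decomposition group is either $G$ or a proper subgroup $H$. By
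Proposition~\ref{cyclic} and (c), the right hand side has integral zero.
This contradicts $m(\Spec K)=1$.
\end{proof}

We can now prove the classification. Its new part is the implication from
(ii) to (iii). The other implications go back to Ax, and we include their
proofs for completeness.

\begin{theorem}\label{main}
For any field $K$, in the language of rings, the following are equivalent.
\begin{itemize}
\item[(i)] Every definable injection of a definable set into itself is
surjective.
\item[(ii)] There is no nonempty definable set $Y$ with $Y\sqcup Y\cong Y$.
\item[(iii)] Either $K$ is finite, or $K$ is perfect and PAC and $\Gal(K)$
is procyclic.
\item[(iv)] $K$ satisfies every sentence which holds in all algebraic
extensions of finite fields.
\end{itemize}
These are therefore exactly the fields with a non-trivial partially ordered
Grothendieck ring.
\end{theorem}

\begin{proof}
We have seen that (ii) is equivalent to the weak pigeonhole principle, and
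that it follows from (i).

Assume (ii). To prove (iii) we may suppose that $K$ is infinite and not
algebraically closed. By Proposition~\ref{index}(i), $K$ is perfect. So it
has a Kummer pair of index greater than $1$, and this index is finite by
Proposition~\ref{index}(ii). Thus $(*)$ holds, and Corollary~\ref{star}
gives (iii).

Assume (iii), with $K$ infinite. The absolute Galois group of a PAC field is
projective \cite[Theorem 11.6.2]{FJ}, so $\Gal(K)$ is isomorphic to
$\Gamma=\prod_{l\in S}\Z_l$ for some set $S$ of primes. Let $K_a$ be the
algebraic closure of the prime field in $K$. Its absolute Galois group is a
quotient of $\Gamma$, and so is procyclic. By \cite{Ax}, there is an
infinite ultraproduct $F$ of finite fields $F_i$ in which the algebraic
closure of the prime field is $K_a$. Let $F_i'$ be the union of the finite
extensions of $F_i$ whose degree has no prime factor in $S$, and let $F'$ be
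the corresponding ultraproduct. Then $F'$ is perfect and
$\Gal(F')\simeq\Gamma$. It is PAC by Weil's estimates, which show that both
infinite ultraproducts and infinite algebraic extensions of finite fields
are PAC. An irreducible polynomial over $K_a$ stays irreducible over $F$.
All prime factors of its degree lie in $S$, so it stays irreducible over
$F'$. Hence $K_a$ is algebraically closed in $F'$. Any two epimorphisms
$\Gamma\to\Gal(K_a)$ differ by an automorphism of $\Gamma$. So there is an
isomorphism $\Gal(K)\to\Gal(F')$ which commutes with restriction to
$\Gal(K_a)$. By the elementary equivalence theorem for perfect PAC fields
\cite[Theorem 20.3.3]{FJ}, $K$ is elementarily equivalent to $F'$. This
proves (iv).

Finally, (i) is expressed by a set of sentences. To deduce it from (iv), we
may therefore suppose that $K$ is algebraic over a finite field. Let
$f:X\to X$ be a definable injection, with $X\subset K^n$, and let $y\in X$.
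Choose a finite subfield $\F_q$ which contains the parameters and the
coordinates of $y$. The automorphism $x\mapsto x^q$ of $K$ commutes with
$f$. So $f$ maps the finite set $X\cap\F_q^n$ injectively into itself, and
$y$ lies in its image.
\end{proof}

Here are some consequences. Call a field \emph{paradoxical} if it has a
nonempty definable set $Y$ with $Y\sqcup Y\cong Y$.
\begin{itemize}
\item The henselization of a PAC field at a non-trivial valuation is
separably closed \cite[Corollary 11.5.5]{FJ}. So every $\Z$-valued field is
paradoxical in the language of rings, whether or not its valuation ring is
definable. So is every non-trivially valued henselian field which is not
algebraically closed.
\item Every field with a non-cyclic finite Galois extension is paradoxical.
Examples are the maximal abelian and the maximal solvable extension of $\Q$.
\item The fixed field of an element $\sigma\in\Gal(\Q)$ satisfies the
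pigeonhole principle if and only if every geometrically integral variety
over it has a rational point.
\item A PAC field which is not separably closed has the independence
property \cite{Du}. So an infinite stable field, or more generally an
infinite field without the independence property, is either algebraically
closed or paradoxical.
\end{itemize}

In $\R$ and in $\Q_p$ the line already contains two disjoint definable
copies of itself. We end by asking whether affine spaces always detect the
paradox. Recall that a field is \emph{bounded} if it has only finitely many
separable extensions of each finite degree.

\begin{theorem}\label{affine}
\textup{(i)} If $K$ is a bounded paradoxical field, then
$(k+1)K^n\leq kK^n$ for some $k$ and $n$.

\textup{(ii)} Let $p$ be a prime, and let $K$ be a PAC field of
characteristic zero such that $\Gal(K)$ is a free pro-$p$ group of infinite
rank. Then $K$ is paradoxical, but $(k+1)K^n\not\leq kK^n$ for all $k$ and
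$n$.
\end{theorem}

\begin{proof}
(i) By Theorem~\ref{main}, $K$ is infinite and not algebraically closed. By
Proposition~\ref{index}(i) we may suppose that it is perfect. It then has a
Kummer pair of index greater than $1$, and the index is finite because $K$
is bounded. If the conclusion failed, then $(*)$ would hold. By
Corollary~\ref{star} and Theorem~\ref{main}, $K$ would not be paradoxical.

(ii) The field $K$ is paradoxical by Theorem~\ref{main}. Let $\mathcal C$ be
the class of fields which satisfy the hypothesis of (ii). We use three known
facts. First, every field of characteristic zero with pro-$p$ absolute
Galois group is relatively algebraically closed in some member of
$\mathcal C$ \cite[Theorem 23.1.1]{FJ}. Second, the members of $\mathcal C$
are Frobenius fields with the same finite Galois groups, so an isomorphism
between relatively algebraically closed subfields of two of them is an
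elementary map \cite[Chapters 24 and 30]{FJ}. Third, in these fields the
model-theoretic algebraic closure of a subfield is its relative algebraic
closure \cite{ChH}.

Suppose that $f:\{0,\dots,k\}\times K^n\to\{1,\dots,k\}\times K^n$ is a
definable injection. Let $x$ be an $n$-tuple of indeterminates, and let $E$
be the fixed field of a Sylow $p$-subgroup of $\Gal(K(x))$. This subgroup
maps onto $\Gal(K)$, so $K$ is algebraically closed in $E$. Choose
$K'\in\mathcal C$ in which $E$ is algebraically closed. Then $K'$ is an
elementary extension of $K$, and every automorphism of $E$ is elementary in
$K'$.

Fix $i$ and write $f(i,x)=(j,y)$. The tuples $x$ and $y$ are definable from
each other over $K$, so $y$ is a transcendence basis of $E$ over $K$. Let
$P$ be a Sylow $p$-subgroup of $\Gal(K(y))$ which contains $\Gal(E)$. Then
$\Gal(E)=P\cap\Gal(K(x,y))$ is open in $P$. If $\Gal(E)\neq P$, then its
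normalizer $P'$ in $P$ is strictly larger than $\Gal(E)$. The elements of
$P'$ induce automorphisms of $E$ which fix $K(y)$. Being elementary, these
also fix $x$. So $P'$ is a pro-$p$ subgroup of $\Gal(K(x))$, which
contradicts the choice of $E$. Hence $\Gal(E)=P$. Since Sylow subgroups are
conjugate, the $K$-isomorphism $K(x)\to K(y)$ with $x\mapsto y$ extends to
an automorphism of $E$. So $x$ and $y$ have the same type over $K$, and
$(j,x)$ lies in $f(\{i\}\times K'^n)$. Two values of $i$ give the same $j$,
which contradicts the injectivity of $f$.
\end{proof}

\begin{remark}
\leavevmode
\begin{itemize}
\item The weak pigeonhole principle passes from a structure $\M$ to every
field definable in $\M$. So if $\M$ satisfies it, then all these fields are
as in Theorem~\ref{main}(iii), whatever the language of $\M$.
\item Theorem~\ref{main} also classifies the integral domains which satisfy
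either principle. Indeed, if $a$ is a nonzero element which is not a unit,
then $x\mapsto ax$ and $x\mapsto1+ax$ are injections with disjoint images.
\item Theorem~\ref{main} does not decide which paradoxical fields have a
trivial Grothendieck ring when the order is ignored. Both cases occur: this
ring is $\Z$ for $\R$ \cite{KS}, and it is trivial for $\Q_p$ \cite{CH}.
\end{itemize}
\end{remark}

\begin{thebibliography}{AMSW}

\bibitem[AMSW]{AMSW} S. Anscombe, D. Macpherson, C. Steinhorn and D. Wolf,
\emph{Multidimensional asymptotic classes}, arXiv:2408.00102.

\bibitem[Ax]{Ax} J. Ax, \emph{The elementary theory of finite fields}, Ann.
of Math. (2) \textbf{88} (1968), 239--271.

\bibitem[BH]{BH} \"O. Beyarslan and E. Hrushovski, \emph{On algebraic
closure in pseudofinite fields}, J. Symbolic Logic \textbf{77} (2012),
1057--1066.

\bibitem[ChH]{ChH} Z. Chatzidakis and E. Hrushovski, \emph{Perfect
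pseudo-algebraically closed fields are algebraically bounded}, J. Algebra
\textbf{271} (2004), 627--637.

\bibitem[C]{C} R. Cluckers, \emph{Grothendieck rings of Laurent series
fields}, J. Algebra \textbf{272} (2004), 692--700.

\bibitem[CH]{CH} R. Cluckers and D. Haskell, \emph{Grothendieck rings of
$\Z$-valued fields}, Bull. Symbolic Logic \textbf{7} (2001), 262--269.

\bibitem[De]{De} P. Deligne, \emph{La conjecture de Weil. I}, Publ. Math.
Inst. Hautes \'Etudes Sci. \textbf{43} (1974), 273--307.

\bibitem[Du]{Du} J.-L. Duret, \emph{Les corps faiblement alg\'ebriquement
clos non s\'eparablement clos ont la propri\'et\'e d'ind\'ependance}, Model
theory of algebra and arithmetic, Lecture Notes in Math., vol. 834,
Springer, 1980, 136--162.

\bibitem[FJ]{FJ} M. Fried and M. Jarden, \emph{Field arithmetic}, third
edition, Springer, 2008.

\bibitem[H]{H} I. Halupczok, \emph{A measure for perfect PAC fields with
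pro-cyclic Galois group}, J. Algebra \textbf{310} (2007), 371--395.

\bibitem[Ka]{Ka} M. Kapranov, \emph{The elliptic curve in the S-duality
theory and Eisenstein series for Kac--Moody groups}, arXiv:math/0001005.

\bibitem[K]{K} J. Kraj\'{\i}\v{c}ek, \emph{Approximate Euler
characteristic, dimension, and weak pigeonhole principles}, J. Symbolic
Logic \textbf{69} (2004), 201--214.

\bibitem[KS]{KS} J. Kraj\'{\i}\v{c}ek and T. Scanlon, \emph{Combinatorics
with definable sets: Euler characteristics and Grothendieck rings}, Bull.
Symbolic Logic \textbf{6} (2000), 311--330.

\bibitem[L]{L} D. Litt, \emph{Zeta functions of curves with no rational
points}, Michigan Math. J. \textbf{64} (2015), 383--395.

\bibitem[S]{S} T. Scanlon, \emph{Fields admitting nontrivial strong ordered
Euler characteristics are quasifinite}, preprint.

\bibitem[St]{St} H. Stichtenoth, \emph{Algebraic function fields and
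codes}, second edition, Springer, 2009.

\bibitem[W]{W} S. Wagon, \emph{The Banach--Tarski paradox}, Cambridge
University Press, 1985.

\end{thebibliography}

\end{document}
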